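\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\alg}{\mathsf{ALG}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\cost}{cost}

\title{Online Matching in Local Arrival Models:\\ One Formula, and No Power for Free Disposal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The optimal competitive ratio of online matching depends on how the graph arrives, and it has so far been determined one arrival model at a time. The same is true of the question whether free disposal, the right to drop edges matched earlier, improves this ratio.

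We settle both questions for unweighted fractional matching in all \emph{local} arrival models. In such a model, edges come in batches and each vertex of a batch plays one of finitely many roles. The only constraints are which roles may be adjacent and which may follow one another. One-sided vertex arrival, general vertex arrival and edge arrival are examples. We prove the following.

1. The optimal ratio of every local model is given by an explicit min-max formula about a single vertex. One primal-dual algorithm comes arbitrarily close to it in every model, so the online primal-dual framework is complete.

2. The same value is optimal with free disposal, for online fractional vertex cover, and for single-pass semi-streaming bipartite matching and vertex cover. Hence free disposal never improves the ratio, and hardness in any one of these settings transfers to all the others.

3. The ratio $1/2$ of Greedy can be beaten exactly when no two repeatable roles may be adjacent. If every vertex takes part in at most $k$ batches, the optimal ratio is $1/2+\Theta(1/k^2)$ in all of these settings.
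\end{abstract}

\section{Introduction}

In online matching, a graph is revealed piece by piece, and an algorithm commits to edges before it sees the rest. How well it can do depends on what a piece is. Karp, Vazirani and Vazirani~\cite{KVV} introduced one-sided vertex arrival, where the optimal ratio is $1-1/e$, also for fractional algorithms~\cite{KP}. If an edge is revealed when its first endpoint departs, the optimal fractional ratio is $2-\sqrt2$~\cite{HTWZ}. Under general vertex arrival it is about $0.526$: the algorithm is due to Wang and Wong~\cite{WW}, and Tang~\cite{Tang} recently proved it optimal. Under edge arrival, nothing beats the ratio $1/2$ of Greedy~\cite{GKMSW}. Each of these results needed its own hard instance.

\emph{Free disposal}, also called preemption, lets the algorithm drop edges that it matched earlier. Jiang and Zhang~\cite{JZ} asked how much this helps in unweighted matching, and showed that it does help on growing trees and forests. For edge arrival on general graphs, Assadi, Jiang and Xiang~\cite{AJX1,AJX2} then showed that it does not. They also showed that Greedy is optimal among single-pass semi-streaming algorithms. Their construction is designed for edge arrival and for the value $1/2$.

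These results fit a pattern. All the optimal fractional algorithms above have online primal-dual analyses. Moreover, whenever the optimal ratio has been found with free disposal, in a stream, or for online vertex cover, it has equalled the ratio of plain online matching in the same model. No general reason for this was known. Earlier streaming bounds were obtained from online instances by white-box arguments (see~\cite{Kap21,AJX2}), and recent papers on online vertex cover point out that hardness for matching gives no automatic transfer~\cite{TZ,Lu}. This leaves three questions.
\begin{enumerate}
\item Can the optimal ratio be read off from the rules of an arrival model?
\item In which models does free disposal, or a semi-streaming memory, improve that ratio?
\item Can an online primal-dual proof always certify the optimal ratio, so that online matching and online vertex cover are equally hard?
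\end{enumerate}

\subsection{Our Results}

We answer all three questions for a class of models that contains the four above. A \emph{local arrival model} $\cM=(\Sigma,\prec,\sim)$ has a finite set $\Sigma$ of roles. Edges arrive in batches, and each vertex of a batch has a role. The endpoints of an edge must have \emph{compatible} roles, written $a\sim b$. The successive roles of a vertex must form a \emph{chain} $a_1\prec a_2\prec\cdots$. Section~\ref{sec:prelim} gives the full definition.

A \emph{table} $\varphi$ assigns to each role $a$ a nondecreasing function $\varphi_a:[0,1]\to[0,1]$ such that
\begin{equation}\label{eq:table}
\varphi_a(0)=0,\qquad\text{and}\qquad \varphi_a(p)+\varphi_b(1-p)\ge 1\quad\text{for all $p\in[0,1]$ whenever $a\sim b$}.
\end{equation}
A \emph{plan} $\pi$ is a chain $a_1\prec\dots\prec a_m$ together with prices $0<p_1<\dots<p_m\le1$. With the convention $p_{m+1}=\infty$, define
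\begin{equation}\label{eq:R}
\cost(\varphi,\pi)=\sum_{i=1}^m\varphi_{a_i}(p_i)\Bigl(\frac1{p_i}-\frac1{p_{i+1}}\Bigr),
\qquad
R(\cM)=\inf_\varphi\,\sup_\pi\,\cost(\varphi,\pi).
\end{equation}
All ratios in this paper are at most $1$; for vertex cover we use $\opt/\alg$. The optimal ratio of a setting is the supremum of the achievable ratios.

\begin{thm}\label{thm:main}
For every local arrival model $\cM$, the optimal ratio equals $1/R(\cM)$ in each of the following six settings:
\begin{enumerate}
\item[(a)] online primal-dual algorithms;
\item[(b)] online fractional matching without free disposal;
\item[(c)] online fractional matching with free disposal;
\item[(d)] online fractional vertex cover;
\item[(e)] single-pass semi-streaming bipartite matching;
\item[(f)] single-pass semi-streaming bipartite vertex cover.
\end{enumerate}
The hardness holds on bipartite graphs and for randomized algorithms. In (e) and (f), it holds even with $n^{1+o(1/\log\log n)}$ bits of memory.
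\end{thm}

The formula is effective. Let $R_K(\cM)$ be the value of~\eqref{eq:R} when plans may only use prices that are multiples of $1/K$. It is the value of a finite linear program.

\begin{thm}\label{thm:lp}
For every $K\ge2$ we have $R_K\le R\le(1+2/K)R_K$. An optimal solution of the linear program specifies a deterministic primal-dual algorithm with ratio $1/((1+2/K)R_K)$.
\end{thm}

The formula also tells us when Greedy can be beaten. Call a role $a$ \emph{repeatable} if $a\prec a$.

\begin{thm}\label{thm:dichotomy}
If there are repeatable roles $a\sim b$, possibly equal, then $R(\cM)=2$. Otherwise $R(\cM)\le2-1/(330k^2)$, where $k$ is the largest number of non-repeatable roles in a chain. The order $1/k^2$ is tight: if the only constraint is that each vertex lies in at most $k$ batches, then $R\ge1+\cos\frac{\pi}{k+1}$.
\end{thm}

In particular, if the whole graph arrives in $k$ batches, we obtain ratio $1/2+\Omega(1/k^2)$ for fractional matching and fractional vertex cover. The guarantee of Lee and Singla~\cite{LS} for this case is $1/2+2^{-O(k)}$.

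Table~\ref{tab:results} lists some instances of Theorem~\ref{thm:main}. The values in its first three rows are the known optimal ratios for setting~(b). The last two rows follow from Theorem~\ref{thm:dichotomy}.

\begin{table}[ht]
\centering\small
\caption{Optimal ratios. By Theorem~\ref{thm:main}, each value holds in all six settings.}
\label{tab:results}
\begin{tabular}{lll}
\toprule
Model & Optimal ratio & Published tight hardness\\
\midrule
One-sided vertex arrival & $1-1/e$ & (b), (c)~\cite{KVV}; (d)~\cite{WW}; (e)~\cite{Kap13}\\
Edges revealed at departure & $2-\sqrt2$ & (b), (c)~\cite{HTWZ}\\
General vertex arrival & $0.526\ldots$ & (b)~\cite{Tang}\\
At most $k$ batches per vertex & $1/2+\Theta(1/k^2)$ & \\
Edge arrival & $1/2$ & (b)~\cite{GKMSW}; (c), (e), (f)~\cite{AJX2}; (d)~\cite{TZ}\\
\bottomrule
\end{tabular}
\end{table}

A local model allows any graph between compatible roles, and our hard instances use this freedom to create high degrees and many cycles. Forests and bounded-degree graphs are not local models, so there is no conflict with~\cite{JZ}. Our online algorithm is fractional, and we do not claim that it can be rounded without loss. We do not address edge weights.

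\subsection{Overview of Techniques}

The sum in~\eqref{eq:R} has two readings, one for the algorithm and one for the adversary. Theorem~\ref{thm:main} holds because they are the same sum.

\paragraph{Market Clearing.} For the algorithm, $\varphi_a(p)$ is the dual value that a vertex must reach when it has role $a$ and price $p$. To raise its dual by $\Delta$ at price $p$, the vertex takes on matching mass proportional to $\Delta/p$. In each batch we find prices at which these masses form a fractional matching on edges whose two prices add up to $1$. After summation by parts, $\cost(\varphi,\pi)$ bounds the total mass that a vertex takes on during its life. This extends the water-level algorithms of~\cite{KP,WW,HTWZ}. Handling a whole batch by minimizing a potential is in the spirit of Feng and Niazadeh~\cite{FN}.

\paragraph{Mirrored Walks.} For the adversary, the price of a vertex is a fair random walk started near $0$. The probability that it reaches $p_i$ but not $p_{i+1}$ is proportional to $1/p_i-1/p_{i+1}$. Linear programming duality gives a mixture of plans that is expensive for every table, and we let each vertex follow one of these plans as its price rises. Every vertex cover of the resulting graph yields a table, so the graph has a large matching. On the other hand, the two sides walk in opposite directions. The final prices therefore cheaply cover all edges whose endpoints see the same future coins.

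Reflected walks with random starting times come from Assadi, Jiang and Xiang~\cite{AJX2}, who solve one particular optimization over walks to obtain the value $1/2$. Our graph of profiles is a relative of their blueprints~\cite{AJX1}. What we add is the formula, and the fact that its dual always produces walks that exactly meet the algorithm.

\paragraph{Hiding the Future.} It remains to hide the edges whose endpoints see different future coins. Here we adapt known tools: random shifts~\cite{TZ}, Ruzsa--Szemer\'edi constructions~\cite{FLNRRS,GKK,Kap21,AJX1}, and subsampling for vertex cover~\cite{AK,AJX2}. We give complete proofs, because the instances have to respect the roles of an arbitrary model.

\subsection{Related Works}

Epstein, Levin, Segev and Weimann~\cite{ELSW} proved hardness for unweighted matching with free disposal under edge arrival, and gave a $1/5.356$-competitive randomized algorithm for weighted edges. Goel, Kapralov and Khanna~\cite{GKK} and Kapralov~\cite{Kap13,Kap21} developed the connection between online and streaming hardness on specific instances. For online vertex cover, Tang and Zhang~\cite{TZ} settled edge arrival by a reduction from blueprints, and Lu~\cite{Lu} excluded approximation factors below $1+\sqrt e/2$ under general vertex arrival. Fully online matching~\cite{HTWZ} lets the algorithm postpone decisions about edges that it has already seen, and lies outside our class.

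\section{Preliminaries}\label{sec:prelim}

\subsection{Problem Definitions}

\paragraph{Local Arrival Models.} A model $\cM=(\Sigma,\prec,\sim)$ consists of a finite set $\Sigma$, a transitive relation $\prec$, and a nonempty symmetric relation $\sim$. Both $a\prec a$ and $a\sim a$ are allowed. By transitivity, a subsequence of a chain is a chain.

An instance on $n$ known vertices is a finite sequence of batches. A batch consists of a set of vertices, a role for each of them, and a set of new edges among them. Every edge must join compatible roles, and the roles that a vertex receives over time must form a chain. The algorithm sees the roles. The edges of all batches form a simple graph.

The models of Table~\ref{tab:results} are as follows.
\begin{itemize}
\item \emph{One-sided vertex arrival:} $\mathsf{off}\prec\mathsf{off}$ and $\mathsf{on}\sim\mathsf{off}$.
\item \emph{Edges revealed at departure:} $\mathsf{stay}\prec\mathsf{stay}\prec\mathsf{leave}$ and $\mathsf{leave}\sim\mathsf{stay}$.
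\item \emph{General vertex arrival:} $\mathsf{new}\prec\mathsf{old}\prec\mathsf{old}$ and $\mathsf{new}\sim\mathsf{old}$. A vertex whose first role is $\mathsf{old}$ is one that arrived without edges.
\item \emph{Edge arrival:} a single role $a$, with $a\prec a$ and $a\sim a$.
\item \emph{At most $k$ batches per vertex:} roles $1\prec2\prec\dots\prec k$, all pairs compatible.
\end{itemize}
In the first four models, a batch can be split into single stars or single edges of the usual kind, and each such star or edge is itself a batch. So their optimal ratios are those of the usual one-at-a-time versions.

\paragraph{Online Algorithms.} A fractional matching algorithm sets $x_e$ when the batch of $e$ arrives, and keeps the load $\sum_{e\ni u}x_e$ of each vertex at most $1$. With free disposal it may later decrease $x_e$, but never increase it. A fractional vertex cover algorithm maintains nondecreasing values $y_u$, with $y_u+y_v\ge1$ for each revealed edge $(u,v)$. We write $|x|$ and $|y|$ for the sums of the coordinates. The adversary is oblivious. Taking expectations turns a randomized algorithm into a deterministic fractional one, so it suffices to prove online hardness for the latter.

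\paragraph{Semi-Streaming Algorithms.} A semi-streaming algorithm carries at most $n\,\mathrm{polylog}\,n$ bits from one batch to the next. Its computation on the current batch is not restricted. When batches are single edges or stars, which fit in memory, this is the usual information-theoretic model. At the end it outputs an integral matching or vertex cover, which must be feasible and achieve the claimed ratio with probability at least $2/3$.

\subsection{Online Primal-Dual Framework}

A \emph{primal-dual algorithm with ratio $c$} maintains a fractional matching $x$ without disposal and a nondecreasing fractional vertex cover $y$, such that $|x|\ge c|y|$ after every batch. By weak duality, $|x|$ is at most the fractional optimum and $|y|$ is at least that optimum. So the algorithm has ratio $c$ in settings (b), (c) and (d), on all graphs.

\subsection{Tables and Plans}

Write $\kappa=1/K$, and call the multiples of $\kappa$ in $[0,1]$ the \emph{grid}. There are finitely many plans with grid prices, and their costs are linear in the grid values of the table. Nondecreasing grid values in $[0,1]$ that satisfy~\eqref{eq:table} on the grid extend to a table by linear interpolation. Hence $R_K$ is the value of a finite linear program with rational coefficients, and it is attained by a continuous table.

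\begin{lem}\label{lem:limit}
We have $1\le R_K\le R\le2$, and $R_K\to R$ as $K\to\infty$.
\end{lem}
\begin{proof}
If $a\sim b$, then~\eqref{eq:table} forces $\varphi_a(1)=1$, so $R_K\ge1$. Clearly $R_K\le R$. The table $\varphi_a(p)=\mathbf 1[p\ge1/2]$ gives $R\le2$.

Let $\varphi^K$ be optimal for $R_K$, and take a subsequence along which $R_K$ tends to its lower limit. By Helly's selection theorem, along a further subsequence $\varphi^K$ converges pointwise to a table $\varphi$. Fix a plan $\pi$ and round its prices up to the grid. For large $K$ the rounded prices are distinct, so they form a plan. Rounding up does not decrease the table values, and the weights $1/p_i-1/p_{i+1}$ of the rounded plan converge to those of $\pi$. Thus $\cost(\varphi,\pi)\le\liminf R_K$, and so $R\le\liminf R_K$.
\end{proof}

As an example, consider one-sided arrival. Plans with the role $\mathsf{on}$ cost at most $R$ exactly when $\varphi_{\mathsf{on}}(p)\le Rp$ for all $p$. The best choice is then $\varphi_{\mathsf{off}}(p)=(1-R(1-p))^+$. The supremum cost of plans with the role $\mathsf{off}$ is
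\[
1+\int_0^1\frac{\varphi_{\mathsf{off}}(p)}{p^2}\,dp=R\ln\frac R{R-1},
\]
which is at most $R$ exactly when $R\ge e/(e-1)$.

\section{A Market-Clearing Algorithm}\label{sec:alg}

\subsection{The Primal-Dual Algorithm}

Fix $K\ge2$ and a continuous table $\varphi$ attaining $R_K$. Extend each $\varphi_a$ by the constant $\varphi_a(1)$ to the right of $1$. Initially $y=0$, and each batch is handled by Algorithm~\ref{alg:clear}. The next lemma shows that its third step is possible.

\begin{algorithm}[ht]
\caption{Market Clearing}\label{alg:clear}
When a batch $(V',E')$ with roles $a(u)$ arrives:\\
For $u\in V'$ and $p\ge0$, let $d_u(p)=(\varphi_{a(u)}(p)-y_u)^+/(p+\kappa)$\;
Find prices $p_u$ and masses $\lambda_e$ as in Lemma~\ref{lem:clear}\;
$x_e\gets\lambda_e/R_K$ for each $e\in E'$\;
$y_u\gets\max\{y_u,\varphi_{a(u)}(p_u)\}$ for each $u\in V'$\;
\end{algorithm}

\begin{lem}\label{lem:clear}
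There are $p\in[0,1]^{V'}$ and $\lambda\in\mathbb R_{\ge0}^{E'}$ such that:
\begin{enumerate}
\item $p_u+p_v\ge1$ for every $e=(u,v)\in E'$, with equality if $\lambda_e>0$;
\item $\sum_{e\ni u}\lambda_e=d_u(p_u)$ for every $u\in V'$.
\end{enumerate}
\end{lem}
\begin{proof}
Minimize $\sum_u\int_0^{p_u}d_u(s)\,ds$ subject to $p\ge0$ and $p_u+p_v\ge1$ for $(u,v)\in E'$. The objective is continuously differentiable and nondecreasing in each coordinate. Truncating coordinates at $1$ preserves feasibility, so there is a minimizer in $[0,1]^{V'}$.

The constraints are linear, so the Karush--Kuhn--Tucker conditions hold at this minimizer; convexity is not needed. They give multipliers $\lambda,\mu\ge0$ that satisfy the first property, with $d_u(p_u)=\sum_{e\ni u}\lambda_e+\mu_u$ and $\mu_up_u=0$. If $p_u=0$ then $d_u(p_u)=0$. So $\mu=0$ in all cases.
\end{proof}

\begin{lem}\label{lem:load}
Let $a_1\prec\dots\prec a_m$, let $s_1,\dots,s_m\in(0,1]$, and let $0=h_0\le h_1\le\dots\le h_m$ satisfy $h_i\le\varphi_{a_i}(s_i)$. Then
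\[
\sum_{i=1}^m\frac{h_i-h_{i-1}}{s_i+\kappa}\le R_K .
\]
\end{lem}
\begin{proof}
Round $s_i$ up to a grid price $p_i\le s_i+\kappa$. Then $h_i\le\varphi_{a_i}(p_i)$, and it suffices to bound $\sum_i(h_i-h_{i-1})/p_i$. If $p_i\ge p_{i+1}$, deleting index $i$ does not decrease this sum. So we may assume that the prices increase strictly and form a plan $\pi$. The sum then equals $\sum_ih_i(1/p_i-1/p_{i+1})\le\cost(\varphi,\pi)\le R_K$.
\end{proof}

\begin{lem}\label{lem:pd}
Algorithm~\ref{alg:clear} is a primal-dual algorithm with ratio $1/((1+2\kappa)R_K)$.
\end{lem}
\begin{proof}
We check the three requirements.
\begin{itemize}
\item \emph{Dual feasibility.} After the batch of an edge $(u,v)$, we have $y_u+y_v\ge\varphi_{a(u)}(p_u)+\varphi_{a(v)}(1-p_u)\ge1$.
\item \emph{Primal feasibility.} In a batch, $y_u$ grows by $\Delta y_u=(p_u+\kappa)d_u(p_u)$, and the load of $u$ grows by $d_u(p_u)/R_K$. Apply Lemma~\ref{lem:load} to the batches in which $y_u$ grows, with $h_i$ the successive values of $y_u$. It shows that the load is at most $1$.
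\item \emph{Ratio.} In each batch,
\[
\sum_u\Delta y_u=\sum_{(u,v)\in E'}\lambda_{(u,v)}\,(p_u+p_v+2\kappa)=(1+2\kappa)R_K\sum_{e\in E'}x_e .\qedhere
\]
\end{itemize}
\end{proof}

\subsection{Implementation in Small Memory}

\begin{lem}\label{lem:stream}
On bipartite graphs, ratio $1/((1+2\kappa)R_K)-O(1/n)$ is achievable in settings (e) and (f), deterministically and with $O(n\log n)$ bits.
\end{lem}
\begin{proof}
After each batch, round the values $y_u$ up and the new values $x_e$ down to multiples of $n^{-3}$. The cover remains feasible. Lemma~\ref{lem:load}, applied to the values before rounding, still bounds the loads, since rounding up only shrinks later increments. A value $y_u$ changes only when $u$ receives an edge, so $O(n^2)$ roundings occur. Thus $|y|\le(1+2\kappa)R_K|x|+O(1/n)$.

The decisions of the algorithm depend only on $y$ and the current batch, so we may modify the stored $x$. Whenever its support contains a cycle, which is even, we alternately add and subtract along the cycle until an edge vanishes. This preserves all loads and keeps the support a forest. At the end, this forest contains an integral matching of size at least $|x|$.

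For vertex cover, also store a spanning forest of the graph, which gives a bipartition at the end. For $\theta\in(0,1]$, the left vertices with $y_u\ge\theta$ and the right vertices with $y_v>1-\theta$ form a cover. Its average size over $\theta$ is $|y|$, and we output the smallest such cover. Weak duality gives both ratios.
\end{proof}

\section{From Plans to Mirrored Walks}\label{sec:walks}

We now turn to hardness. Fix $c$ with $1/R<c\le1$; if there is no such $c$, there is nothing to prove. By Lemma~\ref{lem:limit}, we can fix $K\ge2$ and $\varepsilon\in(0,1)$ with
\begin{equation}\label{eq:choice}
c\,(1-\varepsilon)^2R_K>1 .
\end{equation}
Linear programming duality gives a rational distribution on grid plans whose expected cost is at least $R_K$ against every table. Equivalently, there is a finite multiset $\cP$ of grid plans with
\begin{equation}\label{eq:mix}
\sum_{\pi\in\cP}\cost(\varphi,\pi)\ge|\cP|\,R_K\qquad\text{for every table }\varphi .
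\end{equation}

Consider the fair walk on the grid with steps $\pm\kappa$, absorbed at $0$ and $1$. From a grid point $p$, it ever reaches a grid point $p'\ge p$ with probability $p/p'$. Choose $L\ge1$ so that the walk started at $\kappa$ reaches each grid point $p>0$ within $L$ steps with probability at least $(1-\varepsilon)\kappa/p$. Choose an integer $T\ge L/\varepsilon$.

\paragraph{Agents.} There are $T$ rounds. Each agent $\alpha$ has a side $\sigma\in\{+1,-1\}$. Given coins $\xi\in\{\pm1\}^T$, it has a price $X_t(\alpha,\xi)$ in round $t$, and it \emph{acts} with some role in certain rounds. There are two kinds of agents.
\begin{itemize}
\item There is a \emph{walking} agent for each $\pi\in\cP$, side $\sigma$ and starting round $t_0\in[T]$. Its price is $\kappa$ up to and including round $t_0$. In each later round $t$, the price changes by $\sigma\kappa\xi_t$, unless it is already $0$ or $1$. For each entry $(a_i,p_i)$ of $\pi$, the agent acts with role $a_i$ in the first round $t\ge t_0$ in which its price is $p_i$, if there is one.
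\item Let $N=2T|\cP|$ be the number of walking agents. For each role $a$, side $\sigma$ and round $t$, there are $N+1$ \emph{idle} agents. Their price is always $0$, and they act only in round $t$, with role $a$.
\end{itemize}
A walking agent reaches $p_1,p_2,\dots$ in this order. So every agent acts at most once per round, and its roles form a chain. Its prices and actions up to round $t$ depend only on $\xi_1,\dots,\xi_t$.

\paragraph{Profiles.} A \emph{profile} is a pair $(\alpha,\xi)$. Two profiles are \emph{linked in round $t$} if they lie on opposite sides, both act in round $t$, their roles are compatible, and their prices in that round add up to at least $1$. Their coins need not agree.

Let $H$ be the bipartite graph on the profiles in which two profiles are adjacent if they are linked in some round. Let $\nu$ be its maximum matching size. Prices are martingales, so the total final price is
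\[
W:=\sum_{(\alpha,\xi)}X_T(\alpha,\xi)=2T|\cP|\cdot2^T\kappa .
\]

\begin{lem}\label{lem:mirror}
If $(\alpha,\xi)$ and $(\alpha',\xi')$ are linked in round $t$ and $\xi_s=\xi'_s$ for all $s>t$, then $X_T(\alpha,\xi)+X_T(\alpha',\xi')\ge1$.
\end{lem}
\begin{proof}
The sum of the two prices is at least $1$ in round $t$. If one of them ever equals $1$, it stays there and we are done. As long as neither does and the sum is at least $1$, both lie strictly between $0$ and $1$. Both agents are then walking agents that have already started. They move in opposite directions, so the sum does not change.
\end{proof}

\begin{lem}\label{lem:large}
We have $c\nu>W$.
\end{lem}
\begin{proof}
Let $U$ be a minimum vertex cover of $H$, so that $|U|=\nu$ by K\H{o}nig's theorem. We extract a table from $U$. For a side $\sigma$ and a round $t$, set $\varphi^{\sigma,t}_a(p)=1$ if $U$ contains every profile on side $\sigma$ that acts in round $t$ with role $a$ at a price of at least $p$. Otherwise set $\varphi_a^{\sigma,t}(p)=0$. This function is nondecreasing in $p$, and it has two further properties.
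\begin{itemize}
\item $\varphi^{\sigma,t}_a(0)=0$. Indeed, idle profiles are never linked to each other, so $|U|\le N2^T$. But $(N+1)2^T$ idle profiles act on side $\sigma$ in round $t$ with role $a$.
\item If $a\sim b$, then $\varphi^{\sigma,t}_a(p)+\varphi^{-\sigma,t}_b(1-p)\ge1$. Otherwise two profiles outside $U$ would be linked.
\end{itemize}
Hence the average $\varphi$ of $\varphi^{\sigma,t}$ over both sides and all $t\in\{L+1,\dots,T\}$ is a table.

Fix $\pi\in\cP$, a side $\sigma$, an index $i$ of $\pi$, and a round $t>L$. Let $Q(\pi,\sigma,i,t)$ be the set of walking profiles with plan $\pi$ and side $\sigma$ whose last action is the $i$-th one and takes place in round $t$. These sets are pairwise disjoint.

Let $\tau$ be the number of steps that the walk from $\kappa$ needs to reach $p_i$. An agent with starting round $t_0\le t$ performs its $i$-th action in round $t$ with probability $\Pr[\tau=t-t_0]$. Given this, it never acts again with probability at least $1-p_i/p_{i+1}$. Summing over $t_0$,
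\[
|Q(\pi,\sigma,i,t)|\ge2^T\Pr[\tau\le L]\Bigl(1-\frac{p_i}{p_{i+1}}\Bigr)\ge(1-\varepsilon)2^T\kappa\Bigl(\frac1{p_i}-\frac1{p_{i+1}}\Bigr).
\]
If $\varphi^{\sigma,t}_{a_i}(p_i)=1$, then $Q(\pi,\sigma,i,t)\subseteq U$. Therefore, by~\eqref{eq:mix},
\[
\nu\ge\sum_{\pi,\sigma,i,t}\varphi^{\sigma,t}_{a_i}(p_i)\,|Q(\pi,\sigma,i,t)|
\ge(1-\varepsilon)2^T\kappa\cdot2(T-L)\sum_{\pi\in\cP}\cost(\varphi,\pi)
\ge(1-\varepsilon)^2R_KW .
\]
The lemma now follows from~\eqref{eq:choice}.
\end{proof}

\section{Hard Instances}\label{sec:hard}

From now on, $H$ and $T$ are fixed. In each instance below, every vertex is secretly assigned a profile. Batch $t$ consists of the vertices whose profiles act in round $t$, with the corresponding roles. Its edges join only vertices whose profiles are linked in round $t$. Every such instance is bipartite and is a valid instance of $\cM$.

\subsection{Online Vertex Cover}

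\begin{lem}\label{lem:vc}
No online fractional vertex cover algorithm has ratio $c$.
\end{lem}
\begin{proof}
The vertices are the pairs $(\alpha,z)$ with $z\in\{\pm1\}^T$. Draw $\eta\in\{\pm1\}^T$ uniformly, and give $(\alpha,z)$ the profile $(\alpha,z\eta)$, where the product is coordinatewise. In round $t$, join $(\alpha,z)$ and $(\alpha',z')$ if their profiles are linked in round $t$, $z_s=z'_s$ for all $s>t$, and they are not already adjacent. The first $t$ batches depend only on $\eta_1,\dots,\eta_t$. By Lemma~\ref{lem:mirror}, the final prices form a fractional cover, so $\opt\le W$.

Let $y^t$ be the cover held by the algorithm after round $t$, and put $Y(\alpha,\xi)=\E[y^T(\alpha,\xi\eta)]$. The total weight of $Y$ is $\E[\alg]$. We claim that $Y$ is a fractional cover of $H$.

Suppose that $(\alpha,\xi)$ and $(\alpha',\xi')$ are linked in round $t$. Let $\xi''$ agree with $\xi'$ in the first $t$ coordinates and with $\xi$ in the others. Then $(\alpha,\xi\eta)$ and $(\alpha',\xi''\eta)$ are adjacent after round $t$, so their values under $y^t$ add up to at least $1$. Given $\eta_1,\dots,\eta_t$, the vector $y^t$ is fixed, while $\xi''\eta$ and $\xi'\eta$ have the same distribution. Hence
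\[
\E[y^t(\alpha,\xi\eta)]+\E[y^t(\alpha',\xi'\eta)]\ge1 .
\]
The claim follows because $y^T\ge y^t$. Thus $\E[\alg]\ge\nu>W/c$, while $\opt\le W$ for every $\eta$.
\end{proof}

\subsection{Hiding the Future Coins}

For the remaining settings, the graph has to contain the large matching of $H$, hidden among many similar edges. We use a variant of the construction of~\cite{FLNRRS}. Let $\delta\le1/4$ be a small constant with $1/\delta$ an integer, and let $w$ be a large multiple of $1/\delta$. Asymptotic notation refers to $w\to\infty$.

\begin{lem}\label{lem:rs}
Let $D=2^w$. There is a set $\Lambda$ with $\log|\Lambda|=\Theta(w\log w)$, and for each $j\in[D]$ there are a map $\chi_j:\Lambda\to\{\pm1\}$, an involution $\iota_j$ of $\Lambda$, and a set $B_j\subseteq\Lambda$ of size $2\delta|\Lambda|$, such that for all $z\in\Lambda$:
\begin{enumerate}
\item $\chi_j(\iota_jz)=-\chi_j(z)$;
\item if $z\notin B_j$ and $j'\ne j$, then $\chi_j(\iota_{j'}z)=\chi_j(z)$;
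\item the elements $z,\iota_1z,\dots,\iota_Dz$ are distinct.
\end{enumerate}
\end{lem}
\begin{proof}
Let $q=4^{1/\delta}$. A word in $[q]^w$ agrees in more than $\delta w$ positions with at most $2^wq^{w-\delta w}=q^w/D$ words. So we can greedily choose $D$ words that pairwise agree in at most $\delta w$ positions. View them as subsets $A_1,\dots,A_D$ of $[w]\times[q]$, each of size $w$.

Let $\Lambda=\mathbb Z_{2w}^{[w]\times[q]}$, and let $f_j(z)=\sum_{i\in A_j}z_i\bmod2w$. Set $\chi_j(z)=1$ if $f_j(z)\in[0,w)$, and $\chi_j(z)=-1$ otherwise. Set $\iota_jz=z+\chi_j(z)\mathbf 1_{A_j}$. This changes $f_j$ by $w$ and so flips $\chi_j$, which also shows that $\iota_j$ is an involution.

Let $B_j$ consist of the $z$ with $f_j(z)\bmod w\notin[\delta w,w-\delta w)$. Since $f_j$ is uniformly distributed, $|B_j|=2\delta|\Lambda|$. For $j'\ne j$, the map $\iota_{j'}$ changes $f_j$ by at most $\delta w$, which gives the second property. The third holds because the sets $A_j$ are distinct and nonempty.
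\end{proof}

\paragraph{The Template.} The vertices are the pairs $(\alpha,z)$ with label $z\in\Lambda^T$. Draw $J\in[D]^T$ uniformly, and give $(\alpha,z)$ the profile $(\alpha,\xi)$ with $\xi_s=\chi_{J_s}(z_s)$. Each profile is given to exactly $M=(|\Lambda|/2)^T$ vertices. Hence the number of vertices is $n=M|V(H)|$, and
\[
D=n^{\Theta(1/\log\log n)},\qquad D^T=o(n).
\]
In round $t$, join $(\alpha,z)$ and $(\alpha',z')$ if they are not already adjacent, their profiles are linked in round $t$, and
\[
z'_s\in\{z_s,\ \iota_{J_s}z_s\}\ \text{ for }s\le t,\qquad
z'_s\in\{z_s,\ \iota_1z_s,\dots,\iota_Dz_s\}\ \text{ for }s>t .
\]
We call this random instance the \emph{template}. Its first $t$ batches depend only on $J_{\le t}=(J_1,\dots,J_t)$.

The \emph{order} of an edge of round $t$ is the number of coordinates $s>t$ with $z_s'\ne z_s$. Each such coordinate has a unique \emph{direction} $j$ with $z'_s=\iota_jz_s$. The edge is \emph{exposed} if this direction is $J_s$ for at least one such $s$. It is \emph{special} if this direction is $J_s$ for every such $s$. In particular, edges of order $0$ are special and not exposed.

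\begin{lem}\label{lem:template}
The template has the following properties.
\begin{enumerate}
\item The special edges contain a matching of size $M\nu$.
\item The edges that are not exposed have a fractional cover of weight at most $MW+2\delta Tn$.
\item Given $J_{\le t}$, an edge of round $t$ and order $r$ is exposed with probability at most $T/D$, and special with probability $D^{-r}$.
\end{enumerate}
\end{lem}
\begin{proof}
Call two labels equivalent if $z'_s\in\{z_s,\iota_{J_s}z_s\}$ for all $s$. There are $M$ equivalence classes, and each contains exactly one label for every coin string. So the vertices with labels in one class correspond bijectively to the profiles. Two of these vertices with linked profiles are joined, in the round of the link or earlier, and their edge is special. Thus the special edges contain $M$ disjoint copies of $H$.

For the second property, give each vertex the final price of its profile, plus $1$ if $z_s\in B_{J_s}$ for some $s$. The total weight is at most $MW+2\delta Tn$. Consider a non-exposed edge of round $t$ with no endpoint that received the extra $1$. By Lemma~\ref{lem:rs}, its endpoints have the same coins after round $t$. By Lemma~\ref{lem:mirror}, it is covered.

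The third property holds because $J_{t+1},\dots,J_T$ are uniform and independent of $J_{\le t}$.
\end{proof}

By Lemma~\ref{lem:large}, the constant $g=(c\nu-W)/|V(H)|$ is positive. It does not depend on $\delta$ or $w$, and it satisfies
\begin{equation}\label{eq:gap}
cM\nu=MW+gn .
\end{equation}

\subsection{Free Disposal}

\begin{lem}\label{lem:disposal}
No online fractional matching algorithm with free disposal has ratio $c$.
\end{lem}
\begin{proof}
Present the template. The matching held after round $t$ has size at most $n$ and depends only on $J_{\le t}$. By Lemma~\ref{lem:template}, its expected mass on exposed edges of round $t$ is at most $nT/D$. This mass cannot grow later. By the second property in that lemma and weak duality, the final mass on non-exposed edges is at most $MW+2\delta Tn$. Hence
\[
\E[\alg]\le MW+2\delta Tn+T^2n/D .
\]
For small $\delta$ and large $w$, this is less than $cM\nu$ by~\eqref{eq:gap}. But $\opt\ge M\nu$ for every $J$.
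\end{proof}

\subsection{Semi-Streaming Algorithms}

We now keep each template edge independently, with a probability that depends only on its order, and delete it otherwise. The vertices and roles of the batches are unchanged. Consider an algorithm with $S=o(nD)$ bits of memory. By averaging, we may fix its random bits. The next lemma says that it learns little about a set of edges that is selected by the future.

\begin{lem}\label{lem:memory}
Fix a round $t$, one of the two statuses ``kept'' and ``deleted'', and numbers $\theta,\gamma,\ell>0$. Let $B$ be a set of template edges of round $t$ that is determined by $J$. Suppose that:
\begin{itemize}
\item each template edge of round $t$ lies in $B$ with probability at most $\theta$, given $J_{\le t}$;
\item given $J$, each edge of $B$ has the fixed status with probability at most $1-\gamma$.
\end{itemize}
Let $B'\subseteq B$ be determined by $J$ and the output of the algorithm. Then the probability that $|B'|\ge\ell$ and all edges of $B'$ have the fixed status is at most $(\theta S+1)/(\gamma\ell)$.
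\end{lem}
\begin{proof}
Condition on $J_{\le t}$ and on the statuses in earlier rounds. Let $Z$ be the vector of statuses in round $t$, and let $\Pi$ be the memory after round $t$. Let $F$ consist of $J_{t+1},\dots,J_T$ and the statuses in later rounds. Then $F$ is independent of $(Z,\Pi)$. The set $B$ is a function of $F$, and $B'$ is a function of $(F,\Pi)$.

Order the edges of round $t$. The coordinates of $Z$ are independent, so for any fixed set $B$ the mutual information satisfies
\[
I(Z_B;\Pi)=\sum_{e\in B}I\bigl(Z_e;\Pi,(Z_{e'})_{e'\in B,\,e'<e}\bigr)\le\sum_{e\in B}I(Z_e;\Pi,Z_{<e})=\sum_{e\in B}I(Z_e;\Pi\mid Z_{<e}).
\]
Averaging over $F$ and using the chain rule gives $I(Z_B;\Pi\mid F)\le\theta\,I(Z;\Pi)\le\theta S$.

Let $\beta$ be the probability of the event in the lemma. If $Z_B$ were resampled independently of $\Pi$ given $F$, the event would have probability at most $(1-\gamma)^\ell\le2^{-\gamma\ell}$. The data processing inequality for relative entropy therefore gives $I(Z_B;\Pi\mid F)\ge\beta\gamma\ell-1$. Combining the two bounds proves the lemma.
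\end{proof}

\begin{lem}\label{lem:smatch}
No algorithm with $n^{1+o(1/\log\log n)}$ bits has ratio $c$ for bipartite matching.
\end{lem}
\begin{proof}
Keep each edge with probability $1-\delta$. By Lemma~\ref{lem:template} and a Chernoff bound, $\opt\ge(1-2\delta)M\nu$ with probability $1-o(1)$. In that case, by~\eqref{eq:gap}, a successful output has at least $MW+gn-2\delta n$ edges, all of them kept. At most $MW+2\delta Tn$ of these are not exposed. So for small $\delta$, some round contributes at least $\ell=gn/(2T)$ exposed edges to the output.

For each round, apply Lemma~\ref{lem:memory} with $B$ its exposed edges, $B'$ those in the output, the status ``kept'', $\theta=T/D$ and $\gamma=\delta$. The success probability is at most $o(1)+T(TS/D+1)/(\delta\ell)=o(1)$.
\end{proof}

\begin{lem}\label{lem:scover}
No algorithm with $n^{1+o(1/\log\log n)}$ bits has ratio $c$ for bipartite vertex cover.
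\end{lem}
\begin{proof}
Keep all edges of order $0$, and keep an edge of order $r\ge1$ with probability $\delta D^{1-r}$.

We first bound $\opt$. A vertex has at most $|V(H)|\,TD^{r-1}$ exposed template edges of a given round and order $r$. Indeed, there are $|V(H)|$ choices for the other agent and the set of coordinates where the labels differ. There are then at most $rD^{r-1}$ choices for the directions in the future coordinates. So the expected number of kept exposed edges is at most $C\delta n$, where $C=T^3|V(H)|$. By Markov's inequality, with probability at least $1-\sqrt\delta$ there are at most $C\sqrt\delta\,n$ of them. The graph is bipartite, so in that case Lemma~\ref{lem:template} and~\eqref{eq:gap} give, for small $\delta$,
\[
\opt\le MW+2\delta Tn+C\sqrt\delta\,n\le cM\nu-gn/2 .
\]

A successful output then has size at most $\opt/c\le M\nu-gn/2$. By the first property in Lemma~\ref{lem:template}, it leaves at least $gn/2$ special template edges uncovered. All of them must have been deleted, so their orders are positive. At least $\ell=gn/(2T^2)$ of them share a round $t$ and an order $r$.

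For each pair $(t,r)$, apply Lemma~\ref{lem:memory} with $B$ the special edges of that round and order, $B'$ the uncovered ones, the status ``deleted'', $\theta=D^{-r}$ and $\gamma=\delta D^{1-r}$. The resulting probability is at most
\[
\frac{D^{-r}S+1}{\delta D^{1-r}\ell}=O\Bigl(\frac S{nD}+\frac{D^T}n\Bigr)=o(1).
\]
Hence the success probability is at most $\sqrt\delta+o(1)$, which is less than $2/3$.
\end{proof}

\subsection{Combining the Bounds}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lp}]
By Lemmas~\ref{lem:pd} and~\ref{lem:stream}, the optimal ratio in each of the six settings is at least $1/((1+2/K)R_K)$. Since $R_K\le R$ and $K$ is arbitrary, it is at least $1/R$.

Conversely, let $c>1/R$. Lemma~\ref{lem:disposal} excludes ratio $c$ in setting (c), and hence in (a) and (b). Lemmas~\ref{lem:vc}, \ref{lem:smatch} and~\ref{lem:scover} exclude it in (d), (e) and (f). This proves Theorem~\ref{thm:main}. Comparing it with Lemma~\ref{lem:pd} gives $R\le(1+2/K)R_K$, which completes the proof of Theorem~\ref{thm:lp}.
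\end{proof}

\section{When Greedy Can Be Beaten}

By Theorem~\ref{thm:main}, designing an algorithm amounts to choosing a table, and proving hardness amounts to choosing plans. We do one of each.

\subsection{A Table That Beats Greedy}

\begin{lem}\label{lem:ramp}
Suppose that no two repeatable roles are compatible, and that a chain contains at most $k$ non-repeatable roles. Then $R\le2-1/(330k^2)$.
\end{lem}
\begin{proof}
Let $\Delta=1/(18k)$, $s=2\Delta^2$ and $\mu=(1+s-\Delta)/2$. Define the ramps
\[
f(p)=\min\{1,(p-\mu)^+/\Delta\},\qquad h(p)=f(p+s).
\]
Then $h\ge f$ and $h(p)+f(1-p)=1$, and both functions vanish on $[0,1/3]$. Assign $f$ to the repeatable roles and $h$ to the others. Every compatible pair contains a non-repeatable role, so this is a table.

The cost of a plan equals $\int_0^\infty Y(p)p^{-2}\,dp$, where $Y(p)=\varphi_{a_i}(p_i)$ on $[p_i,p_{i+1})$ and $Y=0$ before $p_1$. On the interval of a repeatable role, $Y\le f$. On the interval of a non-repeatable role, $Y(p)-f(p)\le(p_i+s-p)^+/\Delta$, and $Y=0$ unless $p_i\ge1/3$. Thus each non-repeatable role adds at most $9s^2/(2\Delta)$ to the integral of $f(p)p^{-2}$. Integration by parts and the convexity of $1/p$ give
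\[
\int_0^\infty\frac{f(p)}{p^2}\,dp=\frac1\Delta\int_\mu^{\mu+\Delta}\frac{dp}p
\le\frac1{1+s-\Delta}+\frac1{1+s+\Delta}\le\frac2{1+s-\Delta^2}=\frac2{1+\Delta^2}.
\]
Since $9ks^2/(2\Delta)=\Delta^2$, every plan costs at most
\[
\frac2{1+\Delta^2}+\Delta^2\le2-\Delta^2+2\Delta^4\le2-\frac1{330k^2}.\qedhere
\]
\end{proof}

\subsection{A Pair of Hard Plans}

\begin{lem}\label{lem:cheb}
Suppose that there are chains $a_1\prec\dots\prec a_k$ and $b_1\prec\dots\prec b_k$ with $a_i\sim b_j$ for all $i,j$. Then $R\ge1+\cos\frac\pi{k+1}$.
\end{lem}
\begin{proof}
The case $k=1$ is in Lemma~\ref{lem:limit}, so let $k\ge2$ and $\theta=\pi/(k+1)$. For $1\le i<k$, put
\[
z_i=\frac{\sin i\theta}{\sin(i+1)\theta},\qquad p_i=\frac{z_i}{1+z_i},
\]
and put $z_k=\infty$ and $p_k=1$. For $1\le i<k$ we have $z_{k-i}=1/z_i$, so $p_{k-i}=1-p_i$. We also have $1/z_{i+1}=2\cos\theta-z_i$, and therefore
\[
\omega_i:=\frac1{p_i}-\frac1{p_{i+1}}=\frac1{z_i}-\frac1{z_{i+1}}=z_i+\frac1{z_i}-2\cos\theta>0 .
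\]
So the prices increase, and $\omega_i=\omega_{k-i}$.

Use these prices with each of the two chains. For any table, the last term of each plan equals $1$. By~\eqref{eq:table}, the two costs add up to
\[
2+\sum_{i<k}\omega_i\bigl(\varphi_{a_i}(p_i)+\varphi_{b_{k-i}}(1-p_i)\bigr)\ge2+\sum_{i<k}\omega_i=2+\frac1{z_1}=2+2\cos\theta .
\]
Hence one of the two plans costs at least $1+\cos\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
If $a\sim b$ and both roles are repeatable, Lemma~\ref{lem:cheb} applies for every $k$. Together with Lemma~\ref{lem:limit}, this gives $R=2$. Otherwise there is a non-repeatable role, and by transitivity each such role occurs at most once in a chain. So $1\le k\le|\Sigma|$, and Lemma~\ref{lem:ramp} applies. For the model with at most $k$ batches per vertex, apply Lemma~\ref{lem:cheb} with $a_i=b_i=i$.
\end{proof}

\end{document}
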